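# A Bounded Protocol for Envy-Free and Proportional Cake Cutting with Connected Pieces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study envy-free cake cutting when every agent must receive a single interval. If the whole cake has to be handed out, Stromquist showed that no finite protocol exists for three or more agents. If some cake may be discarded, the natural goal is to remain exactly envy-free while giving each of the $n$ agents at least $1/n$ of her total value. This was known to be possible only for $n\le 3$. For four agents the best guarantee was $1/7$, and in general it was $1/(3n)$. We attain $1/n$ for every $n$, with a deterministic protocol that makes at most $n^{2n+2}$ Robertson–Webb queries. With $n^{O(n)}\varepsilon^{-(n-1)}$ queries, we can also ensure that the discarded cake is worth at most $\varepsilon$ to every agent. Our protocol trims pieces, as does the CORE protocol of Amanatidis et al., but lets each boundary have its own cutter.

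## 1 Introduction

In the cake-cutting problem, the interval $[0,1]$ is to be divided among $n$ agents, each of whom has her own measure on it. An allocation is *envy-free* if nobody prefers another agent's piece, and *proportional* if everybody values her piece at $1/n$ or more. When the cake stands for time or for a strip of land, one also wants each piece to be *connected*.

Connected envy-free allocations of the whole cake always exist [22, 24], but for $n\ge3$ no finite protocol can find one [23]. Most algorithmic work has therefore given up connectivity. This led to the finite protocol of Brams and Taylor [8], the bounded protocols of Aziz and Mackenzie [5, 6], the simpler four-agent protocol of Amanatidis et al. [3], and recently to single-exponential and polynomial query bounds [25, 15, 4].

Segal-Halevi, Hassidim and Aumann [20] proposed keeping connectivity and allowing *free disposal* instead. Since discarding everything is envy-free, the issue becomes how much value each agent can be promised. They gave bounded protocols that guarantee $1/3$ for three agents, $1/7$ for four, and $2^{-(n-1)}$ in general. Aziz and Mackenzie [6] improved the general guarantee to $1/(3n)$, using at most $n^{2n+3}$ queries. Identical valuations show that nothing above $1/n$ is possible. Whether $1/n$ can be reached for $n\ge4$ was left open by these works. To our knowledge, not even an unbounded finite protocol was known.

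*Contribution:* We answer this question positively. For every $n$, we give a deterministic protocol that returns a connected, envy-free and proportional allocation after at most $n^{2n+2}$ queries (Theorem 1). We then show that, for any $\varepsilon>0$, a bounded protocol can also keep the discarded cake below $\varepsilon$ in the eyes of every agent (Theorem 5). Thus Stromquist's impossibility disappears once any positive amount of waste is tolerated. Both results hold for arbitrary nonatomic valuations, and envy-freeness and proportionality are exact. Our query bounds are exponential, and we do not know whether polynomially many queries suffice.

*Further related work:* Another way around [23] is to allocate the whole cake and tolerate a little envy. The query complexity of that problem is studied in [9, 13, 11, 16].

Trimming fixed pieces until nobody is envious is the task of the SubCore routine of [6] and of its successors [25, 18, 4]. It corresponds to finding least equilibrium prices in a matching market [10, 1]. Section 4 is a self-contained treatment of this known ingredient. Its Lemma 2 is a form of the perturbation lemma of Alkan, Demange and Gale [2], and the relaxation we use is also described by Aziz [4].

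Our main new ingredient is the family of *menus* in Sections 5 and 6. Valuing a region by the best usable piece inside it is familiar from land division [21]. Applying a fixed-point argument to modified values at the knives is familiar from the division of discrete paths [7, 14].

### An Overview of the Algorithm

*Phase One.* Every agent marks the $n-1$ points that divide the cake into $n$ parts of equal value to her.

*Phase Two.* For each $j$, we choose a cutter, whose $j$th mark becomes the $j$th boundary. This gives $n$ intervals, which we assign to the agents. The CORE protocol then runs $n-1$ rounds in which the agents trim each other's pieces from the left. We try all cutters and all assignments, and return the first outcome that is envy-free and proportional.

The difficulty is to prove that some trial succeeds. One might round an exact envy-free allocation to a fine grid and trim away the resulting envy. However, a trim that is negligible for the agent who asks for it may take most of the piece from its holder. We therefore build the grid into the existence argument itself. We show that there is an exactly envy-free and proportional allocation in which the right endpoint of every piece is a mark from Phase One. Once the right endpoints are known, CORE can find suitable left endpoints.

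### Similarities and Differences with the Algorithm of Amanatidis et al. [3]

Our trimming routine is named after the one in [3], which in turn develops [5], and there are three points of resemblance. First, their CORE protocol keeps the right endpoint of each piece fixed and determines the left endpoint from the competitors' marks. Second, they run CORE several times and prove that one of the runs has the property they need. Third, they exploit *domination* and *correction*: an agent with enough advantage does not care who receives the residue, and the pieces of a CORE run can be permuted to make further progress.

In [3], all boundaries in one run come from a single cutter, and an agent accumulates pieces from several runs. Here the cutters may differ within a run, and only one run is kept, so the pieces stay connected. Analogues of domination and correction appear only in the analysis, where they show that $n-1$ rounds of trimming are enough.

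## 2 Preliminaries

Let $N=\{1,\dots,n\}$ with $n\ge2$. Agent $i$ has a nonatomic probability measure $v_i$ on $[0,1]$, so her value for an interval is continuous in its endpoints. Intervals that share only an endpoint are considered disjoint, and an interval of length zero is considered empty. An agent is *hungry* if she has positive value for every nonempty interval.

**Definition 1.** An *allocation* is a list $(X_1,\dots,X_n)$ of disjoint intervals, where agent $i$ receives $X_i$. The rest of the cake is the *residue*. The allocation is *envy-free* if $v_i(X_i)\ge v_i(X_j)$ for all $i,j$, and *proportional* if $v_i(X_i)\ge1/n$ for all $i$.

### The Robertson–Webb Model

A protocol learns about the valuations through two kinds of queries [19].

- An *evaluation query* gives agent $i$ an interval $[x,y]$ and returns $v_i([x,y])$.
- A *cut query* gives agent $i$ a point $x$ and a value $0\le r\le v_i([x,1])$, and returns a point $y\ge x$ with $v_i([x,y])=r$.

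If a cut query has several valid answers, any of them may be returned. A protocol is *bounded* if its number of queries has an upper bound that does not depend on the valuations.

### Conventions on Ties, Frames, and Marks

We first reduce to hungry agents, using infinitesimal tie-breaking in the spirit of [6]. Call a protocol *comparison-based* if:

- every point it uses is $0$, $1$, or the answer to an earlier cut query;
- every value it uses is a constant plus a linear combination of reported values, with constant coefficients;
- its decisions depend only on the order of these points and on comparisons between these values.

**Lemma 1.** *Suppose that on every instance with hungry agents, a comparison-based protocol stops after a bounded number of steps, makes at most $Q$ cut queries, and returns an allocation that it has checked to satisfy a given list of weak linear inequalities between values. Then an allocation satisfying these inequalities can be found for arbitrary agents with at most $nQ$ queries.*

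*Proof.* We simulate the protocol with values in $\mathbb R^2$, ordered lexicographically. A constant $c$ is represented by $(c,0)$. We maintain an ordered list of virtual points. Each point $p$ has a real position $\bar p$, and positions increase weakly along the list. For each agent $i$, the point also has a label $F_i(p)\in\mathbb R^2$ whose first coordinate is $v_i([0,\bar p])$. Each agent's labels increase strictly along the list. Initially the list holds the two ends of the cake, with labels $(0,0)$ and $(1,0)$.

An evaluation query is answered by subtracting labels. A cut query to agent $i$ asks for a point with a prescribed label $T=(a,b)$. If such a point is in the list, we return it. Otherwise there are consecutive points $p,p'$ with $F_i(p)<T<F_i(p')$. We ask the real agent for a point $y$ with $v_i([0,y])=a$, and replace $y$ by the nearest point of $[\bar p,\bar p']$. This preserves $v_i([0,y])=a$, because $v_i([0,\bar p])\le a\le v_i([0,\bar p'])$.

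We insert a new point between $p$ and $p'$, with position $y$ and with label $T$ for agent $i$. Every other agent $k$ evaluates $[0,y]$. The result lies weakly between the first coordinates of $F_k(p)$ and $F_k(p')$, so we can choose a second coordinate that puts her new label strictly between these two. A simulated cut thus costs at most $n$ queries.

At any moment, and for all sufficiently small $\eta>0$, the map $(a,b)\mapsto a+\eta b$ preserves the order of the labels and the outcomes of all comparisons made so far. Place the virtual points at distinct positions of $[0,1]$, in their order, and interpolate the mapped labels linearly. This gives a hungry instance on which the protocol runs exactly as in the simulation.

Consequently, every simulated cut query has a target between $(0,0)$ and $(1,0)$, at most $Q$ such queries are made, and the simulation ends with an allocation that passes the final check. A weak lexicographic inequality implies the same inequality for first coordinates. Hence the real positions give the required allocation. ∎

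All protocols below are comparison-based. **From now on we assume that the agents are hungry, and we count only cut queries.**

**Definition 2 (Frames and trims).** A *frame* is a list $P=(P_1,\dots,P_n)$ of disjoint nonempty intervals, each with one endpoint designated as its *anchor*. For $0\le y\le|P_j|$, let $P_j(y)$ be what remains of $P_j$ after removing length $y$ at the end opposite the anchor, and let
$$f_{ij}(y)=v_i(P_j(y)).$$
A *trim vector* $t=(t_1,\dots,t_n)$ specifies the pieces $P_j(t_j)$. We write $u_i(t)=\max_j f_{ij}(t_j)$.

An *assignment* is a bijection $\sigma$ from agents to pieces. It *supports* $t$ if $f_{i\sigma(i)}(t_{\sigma(i)})=u_i(t)$ for every $i$. A trim vector is *envy-free* if some assignment supports it.

Each $f_{ij}$ is continuous and strictly decreasing, and vanishes at $|P_j|$. If $t\le t^*$ coordinatewise, then $u_i(t)\ge u_i(t^*)$ for all $i$, and the residue of $t$ is contained in that of $t^*$.

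**Definition 3 (Marks).** The *mark* of agent $i$ on piece $j$ at level $w\ge0$ is
$$m_{ij}(w)=\min\{y: f_{ij}(y)\le w\}.$$

The mark is nonincreasing in $w$, and $f_{ij}(y)\le w$ holds exactly when $y\ge m_{ij}(w)$. If $w\ge v_i(P_j)$, the mark is $0$. Otherwise it is found by one cut query from the left end of $P_j$, with value $v_i(P_j)-w$ for a right anchor and value $w$ for a left anchor. Left anchors are used only in Section 6.

## 3 The Algorithm

Our main theorem is the following.

**Theorem 1.** *For every $n\ge2$, the MAIN PROTOCOL, implemented as in Lemma 1, returns an envy-free and proportional allocation with connected pieces. It makes at most $n^{2n+2}$ queries.*

We describe the two phases and the properties on which they rely, and prove the theorem in Section 3.1.

**Phase One.** Agent $i$ determines points $0=q^i_0<q^i_1<\dots<q^i_n=1$ with $v_i([q^i_{j-1},q^i_j])=1/n$ for all $j$. Let $G_j=\{q^i_j:i\in N\}$ be the set of $j$th marks. In particular, $G_n=\{1\}$.

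**Phase Two.** A *candidate frame* consists of the intervals $P_j=[r_{j-1},r_j]$, anchored on the right, where $0=r_0<r_1<\dots<r_n=1$ and $r_j\in G_j$ for every $j\ge1$. There are at most $n^{n-1}$ candidate frames, one for each choice of cutters.

The subroutine CORE takes a frame and an assignment, and returns a trim vector. Its output need not be envy-free, so we check it. For the moment we use only the following property.

**CORE Property.** *For every frame $P$ and every envy-free trim vector $t^*$ of $P$, there is an assignment $\sigma$ such that CORE$(P,\sigma)$ returns a vector $t\le t^*$ that is supported by $\sigma$.*

> **MAIN PROTOCOL**
>
> *Phase One*
>
> 1. Every agent $i$ marks $q^i_1,\dots,q^i_{n-1}$.
>
> *Phase Two*
>
> 2. For every candidate frame $P$ and every assignment $\sigma$:
>    - (a) Let $t=\text{CORE}(P,\sigma)$, and let $X_i=P_{\sigma(i)}(t_{\sigma(i)})$ for each $i$.
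>    - (b) Every agent evaluates $X_1,\dots,X_n$.
>    - (c) If $(X_1,\dots,X_n)$ is envy-free and proportional, return it.

Each trial starts from the uncut cake. The cake is physically cut only after a trial has succeeded.

### 3.1 Proof of Correctness of the Main Protocol

We rely on two theorems, proved in Sections 4 and 5 respectively.

**Theorem 2.** *The CORE protocol satisfies the CORE Property and makes at most $n(n-1)^2$ cut queries.*

**Theorem 3.** *There is an envy-free and proportional allocation in which, for every $j$, the $j$th piece from the left has its right endpoint in $G_j$.*

*Proof of Theorem 1.* Whatever the protocol returns has passed the test in step 2(c). It remains to show that some trial passes.

Let $[\ell_1,r_1],\dots,[\ell_n,r_n]$ be the pieces given by Theorem 3, from left to right, and let $r_0=0$. The pieces are disjoint and have positive value, so $r_{j-1}\le\ell_j<r_j$. Hence the intervals $[r_{j-1},r_j]$ form a candidate frame $P$. The vector $t^*_j=\ell_j-r_{j-1}$ is an envy-free trim vector of $P$, and $u_i(t^*)\ge1/n$ for all $i$.

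By Theorem 2, there is an assignment $\sigma$ for which CORE$(P,\sigma)$ returns a vector $t\le t^*$ supported by $\sigma$. The resulting allocation is envy-free, and agent $i$ receives value $u_i(t)\ge u_i(t^*)\ge1/n$. So this trial passes.

*Counting queries:* The protocol makes at most
$$Q=n(n-1)+n^{n-1}\cdot n!\cdot n(n-1)^2\le n^{n+2}\,n!$$
cut queries. By Lemma 1 and $n!\le n^{n-1}$, at most $nQ\le n^{2n+2}$ queries suffice for arbitrary agents. ∎

## 4 The CORE Protocol

In each round of CORE, every agent marks how far the other pieces must be trimmed for her not to envy them. Each piece is then trimmed to its furthest mark. For a piece anchored on the right, this is its rightmost mark.

> **CORE$(P,\sigma)$**
>
> 1. Every agent evaluates $P_1,\dots,P_n$. Set $t_j=0$ for all $j$.
> 2. Repeat $n-1$ times:
>    - (a) Every agent $i$ reports $w_i=f_{i\sigma(i)}(t_{\sigma(i)})$.
>    - (b) Every agent $i$ places the mark $m_{ij}(w_i)$ on each piece $j\ne\sigma(i)$.
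>    - (c) Every $t_j$ is replaced by the largest of $t_j$ and the marks on piece $j$.
> 3. Return $t$.

For a poorly chosen assignment, a cycle of agents could keep trimming each other's pieces forever. We show that some assignment avoids this. The tool is a local version of domination.

**Definition 4 (Domination).** Given a trim vector $t$ and $\delta>0$, agent $i$ *$\delta$-dominates* piece $j$ if $t_j\ge\delta$ and $f_{ij}(t_j-\delta)\le u_i(t)$.

In words, she would not envy the holder of piece $j$ even if a length $\delta$ of the residue were returned to it. The next lemma says that the holders of a dominated set of pieces can take back some residue, provided they may permute their pieces.

**Lemma 2 (Correction).** *Let $\sigma$ support $t$. Let $S$ be a nonempty set of pieces, and let $0<\delta\le\min_{j\in S}t_j$. Suppose that every agent $i$ with $\sigma(i)\notin S$ $\delta$-dominates every piece in $S$. Then there is an envy-free trim vector $t'\le t$ with $\sum_jt'_j=\sum_jt_j-\delta$.*

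*Proof.* Write $A=\sigma^{-1}(S)$ and $u_i=u_i(t)$. Let $Z$ be the simplex of nonnegative vectors $(z_j)_{j\in S}$ with sum $\delta$. Let $Y$ be the set of nonnegative matrices $(p_{ij})_{i\in A,\,j\in S}$ whose rows sum to $1$. Map $(z,p)\in Z\times Y$ to the set of all $(z',p')\in Z\times Y$ such that:

- $z'_j>0$ only if column $j$ of $p$ has the smallest column sum;
- $p'_{ij}>0$ only if $j$ maximizes $f_{ij}(t_j-z_j)$ over $j\in S$.

This correspondence has nonempty convex values and a closed graph. By Kakutani's theorem it has a fixed point $(z,p)$.

Let $S'=\{j\in S:z_j>0\}$, which is nonempty. An agent $i$ with $\sigma(i)\in S'$ values her enlarged piece strictly above $u_i$, and she values every piece of $S\setminus S'$ at most $u_i$. So the $|S'|$ rows of these agents put all their mass on the columns in $S'$. Each of those columns has the smallest column sum, which must therefore be at least $1$. The total mass is $|S|$, so every column sums to exactly $1$. By Birkhoff's theorem, there is a bijection $\pi:A\to S$ with $p_{i\pi(i)}>0$ for all $i\in A$.

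Set $t'_j=t_j-z_j$ for $j\in S$, and $t'_j=t_j$ otherwise. Give piece $\pi(i)$ to each $i\in A$, and let the other agents keep their pieces.

An agent $i\in A$ receives her favorite piece in $S$. It is worth at least $f_{i\sigma(i)}(t'_{\sigma(i)})\ge u_i$ to her, so she does not envy the unchanged pieces outside $S$ either. An agent $i\notin A$ still has value $u_i$. She does not envy the unchanged pieces, and for $j\in S$ we have $f_{ij}(t'_j)\le f_{ij}(t_j-\delta)\le u_i$. Thus $t'$ is envy-free. ∎

Now fix an envy-free trim vector $t^*$. The envy-free vectors that are at most $t^*$ form a nonempty compact set, since each of the finitely many assignments supports a closed set of vectors. Let $t$ minimize $\sum_jt_j$ over this set. Let $\sigma$ support $t$, and write $u_i=u_i(t)$. By the definition of $u_i$,
$$m_{ij}(u_i)\le t_j\qquad\text{for all } i,j. \tag{1}$$

**Lemma 3.** *Let $S$ be a nonempty set of pieces with $t_j>0$ for all $j\in S$. Then there are a piece $j\in S$ and an agent $i$ with $\sigma(i)\notin S$ such that $m_{ij}(u_i)=t_j$.*

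*Proof.* Otherwise (1) is strict for all such pairs $i,j$. For a sufficiently small $\delta>0$, the hypotheses of Lemma 2 then hold. Its conclusion contradicts the minimality of $t$. ∎

*Proof of Theorem 2.* We show that CORE$(P,\sigma)$ returns $t$. Let $t^k$ be its vector after $k$ rounds, so that $0=t^0\le t^1\le\cdots$.

First, $t^k\le t$ for all $k$. Indeed, if $t^k\le t$, then in the next round every agent reports $w_i\ge u_i$. By (1), her marks satisfy $m_{ij}(w_i)\le m_{ij}(u_i)\le t_j$.

Next, let $S_k=\{j:t^k_j<t_j\}$. These sets are nested, and they contain only pieces with $t_j>0$. By Lemma 3, $S_0$ cannot contain all the pieces, so $|S_0|\le n-1$.

Suppose $S_k$ is nonempty, and let $i,j$ be given by Lemma 3 for $S_k$. Since $\sigma(i)\notin S_k$, agent $i$ reports exactly $w_i=u_i$ in round $k+1$. She then marks piece $j$ at $t_j$, so $j\notin S_{k+1}$. It follows that $S_{n-1}$ is empty, that is, $t^{n-1}=t$.

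Finally, each of the $n-1$ rounds uses at most $n(n-1)$ cut queries. ∎

### Counting Queries

The factor $n!$ in Theorem 1 comes from trying every assignment. For hungry agents it can be avoided. The trimming routine of Aziz [4] uses $O(n^5\log n)$ queries and returns the envy-free trim vector of a right-anchored frame that is coordinatewise smallest. Calling it once per candidate frame gives $O(n^{n+4}\log n)$ queries in total.

In the other direction, the argument of Procaccia [17] gives a quadratic lower bound for our problem. Answer all queries according to the uniform measure. Proportionality forces the output to consist of the intervals $[(j-1)/n,j/n]$. For each agent, at least $n-3$ of the interior boundaries are not endpoints of her piece. Each of these must occur in one of her queries or answers. Otherwise we could move a little of her value across that boundary, making her envious without changing any answer. A query involves two points, so at least $n(n-3)/2$ queries are needed.

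## 5 Choosing the Cutters

This section proves Theorem 3. For $L>0$, let
$$\Delta=\{\tau=(\tau_0,\dots,\tau_n):0=\tau_0\le\tau_1\le\dots\le\tau_n=L\}.$$
This is a simplex with barycentric coordinates $(\tau_j-\tau_{j-1})/L$. We use Gale's version of the KKM lemma, written in these coordinates.

**Theorem 4 (Gale [12]).** *Let $C_{ij}\subseteq\Delta$ be closed sets, for $i,j\in\{1,\dots,n\}$. Suppose that for every $i$ and every $\tau\in\Delta$ there is a $j$ with $\tau_{j-1}<\tau_j$ and $\tau\in C_{ij}$. Then $\bigcap_iC_{i\sigma(i)}\ne\emptyset$ for some permutation $\sigma$.*

Usually $\tau$ describes the positions of $n-1$ knives, and the agents choose among the intervals between them. Such intervals cannot keep their endpoints on a finite grid while varying continuously. Instead, we offer a *menu* of intervals between each pair of knives, and require only the value of an agent's best item to vary continuously. A new item can then enter a menu as an empty interval and grow.

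**Definition 5 (Menus).** A *menu system* assigns to every $\tau\in\Delta$ and every $j\in\{1,\dots,n\}$ a nonempty finite list $\mathcal M_j(\tau)$ of intervals, called *items*, which may be empty intervals. Writing $U_{ij}(\tau)=\max_{I\in\mathcal M_j(\tau)}v_i(I)$, we require three properties.

- **(M1)** Every $U_{ij}$ is continuous.
- **(M2)** For every $\tau$ there are points $0=b_0\le\dots\le b_n=1$ such that every item of $\mathcal M_j(\tau)$ is contained in $[b_{j-1},b_j]$, and $b_{j-1}=b_j$ whenever $\tau_{j-1}=\tau_j$.
- **(M3)** For every $\tau$ and every agent $i$, there is a $j$ with $U_{ij}(\tau)\ge1/n$.

**Lemma 4.** *For every menu system, there are $\tau\in\Delta$ and items $I_j\in\mathcal M_j(\tau)$, $j=1,\dots,n$, that can be assigned to the agents to form an envy-free and proportional allocation.*

*Proof.* Let $C_{ij}=\{\tau:U_{ij}(\tau)=\max_kU_{ik}(\tau)\}$. These sets are closed by (M1). If $\tau_{j-1}=\tau_j$, then $U_{ij}(\tau)=0$ by (M2), and so $\tau\notin C_{ij}$ by (M3). Every $\tau$ lies in some $C_{ij}$ for each $i$, so Theorem 4 applies. It gives $\sigma$ and a point $\tau\in\bigcap_iC_{i\sigma(i)}$.

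Let $I_{\sigma(i)}$ be agent $i$'s favorite item in $\mathcal M_{\sigma(i)}(\tau)$. The chosen items are disjoint by (M2). For all $i$ and $j$,
$$v_i(I_{\sigma(i)})=U_{i\sigma(i)}(\tau)\ge U_{ij}(\tau)\ge v_i(I_j),$$
so the allocation is envy-free. It is proportional by (M3). ∎

We now construct menus whose items end at the marks of Phase One. Each knife will *pause* whenever it reaches a mark. During the pause, the item ending at that mark grows from nothing to its full length. The knife moves on only after this growth is complete, and this is what gives exact proportionality.

*Proof of Theorem 3.* Let $0=g_0<g_1<\dots<g_M=1$ be the distinct points among all the $q^i_j$, and let $L=2M+1$. Define the knife position $x:[0,L]\to[0,1]$ to equal $g_k$ on $[2k,2k+1]$, and to be linear on each $[2k+1,2k+2]$. This function is continuous and nondecreasing. Define the growth function of $g_k$ by
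$$\theta_k(s)=\min\{1,\max\{0,s-2k\}\}.$$
For each $g_k\in G_j$, the menu $\mathcal M_j(\tau)$ contains the interval with right endpoint $g_k$ and length
$$\theta_k(\tau_j)\cdot\max\{0,\ g_k-x(\tau_{j-1})\}. \tag{2}$$

*(M1).* The endpoints of each item are continuous in $\tau$. Hence so are its values, and so is their maximum over the menu.

*(M2).* Take $b_j=x(\tau_j)$. If the length (2) is positive, then $\tau_j>2k$, so $g_k\le b_j$. Also, the left endpoint of the item is at least $x(\tau_{j-1})=b_{j-1}$.

*(M3).* Fix $\tau$ and an agent $i$, and write $q^i_j=g_{k_j}$. Let $j\ge1$ be the smallest index with $\tau_j\ge2k_j+1$. There is such an index, because $\tau_n=2M+1$ and $k_n=M$.

We claim that $x(\tau_{j-1})\le q^i_{j-1}$. For $j=1$ both sides are $0$. For $j>1$, minimality gives $\tau_{j-1}<2k_{j-1}+1$, so $x(\tau_{j-1})\le g_{k_{j-1}}=q^i_{j-1}$.

Since $\theta_{k_j}(\tau_j)=1$, the menu $\mathcal M_j(\tau)$ contains the item $[x(\tau_{j-1}),q^i_j]$. This item contains $[q^i_{j-1},q^i_j]$, which is worth $1/n$ to agent $i$.

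Lemma 4 now gives an envy-free and proportional allocation. Its pieces $I_1,\dots,I_n$ are nonempty, they appear from left to right by (M2), and $I_j$ has its right endpoint in $G_j$. ∎

## 6 Making the Residue Small

The allocation of Theorem 1 may leave a valuable residue, because an item can be chosen while it is still far from its full length. Allowing anchors on both sides removes this drawback.

**Theorem 5.** *For every $n\ge2$ and $0<\varepsilon\le1$, there is a deterministic protocol that makes $n^{O(n)}\varepsilon^{-(n-1)}$ queries and returns an envy-free and proportional allocation with connected pieces whose residue is worth at most $\varepsilon$ to every agent.*

By [23], no finite protocol achieves $\varepsilon=0$ when $n\ge3$.

Let $K=\lceil1/\varepsilon\rceil$. In Phase One, every agent now divides the cake into $nK$ parts of equal value to her. Let $0=g_0<\dots<g_M=1$ be the resulting distinct points, so $M\le n^2K$. They include all the $q^i_j$, and each *cell* $[g_k,g_{k+1}]$ is worth at most $1/(nK)$ to every agent.

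Extend $k\mapsto g_k$ to a function $g:[0,M]\to[0,1]$ by linear interpolation. Write $\langle s,s'\rangle$ for the interval $[g(s),g(s')]$, which is taken to be empty if $s\ge s'$.

A candidate frame is now specified by integers $0=y_0<y_1<\dots<y_n=M$ and, for each $j$, one of four choices for $P_j$:

- $\langle y_{j-1},y_j\rangle$ or $\langle y_{j-1},y_j-1\rangle$, anchored on the right;
- $\langle y_{j-1},y_j\rangle$ or $\langle y_{j-1}+1,y_j\rangle$, anchored on the left.

Choices that make a piece empty are omitted. There are at most $4^nM^{n-1}$ candidate frames. Phase Two is unchanged, except that step 2(c) also checks that every agent values the residue at most $\varepsilon$.

**Lemma 5.** *Some candidate frame has an envy-free trim vector $t^*$ such that $u_i(t^*)\ge1/n$ for all $i$ and the residue is contained in at most $n-1$ cells.*

*Proof.* We apply Lemma 4 with $L=M$ and two items per menu. For $s\in[0,1]$, let
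$$\varphi(s)=\min\{1,2s\},\qquad\psi(s)=\max\{0,2s-1\}.$$
Given $\tau$ and $j$, put
$$\lambda=\lceil\tau_{j-1}\rceil,\qquad\rho=\lfloor\tau_j\rfloor,\qquad\alpha=\psi(\lambda-\tau_{j-1}),\qquad\beta=\psi(\tau_j-\rho).$$
The menu $\mathcal M_j(\tau)$ consists of
$$I=\big\langle\lambda-\varphi(\alpha),\ \rho+\varphi(\beta)\psi(\alpha)\big\rangle\qquad\text{and}\qquad I'=\big\langle\lambda-\varphi(\alpha)\psi(\beta),\ \rho+\varphi(\beta)\big\rangle.$$
Both items contain $\langle\lambda,\rho\rangle$. Each also has an integer endpoint in these coordinates. For $I$, if $\alpha\le1/2$ its right endpoint is $\rho$, and if $\alpha\ge1/2$ its left endpoint is $\lambda-1$. The case of $I'$ is symmetric.

*(M1).* Fix an agent $i$, and let $V(\lambda,\rho,\alpha,\beta)=\max\{v_i(I),v_i(I')\}$. For fixed integers $\lambda$ and $\rho$, this is continuous in $(\alpha,\beta)\in[0,1]^2$.

At $\alpha=1$, we have $I'\subseteq I=\langle\lambda-1,\rho+\varphi(\beta)\rangle$. If we instead replace $\lambda$ by $\lambda-1$ and take $\alpha=0$, we get $I\subseteq I'=\langle\lambda-1,\rho+\varphi(\beta)\rangle$. Hence
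$$V(\lambda,\rho,1,\beta)=V(\lambda-1,\rho,0,\beta),$$
and symmetrically $V(\lambda,\rho,\alpha,1)=V(\lambda,\rho+1,\alpha,0)$.

Thus $U_{ij}$ is given by a continuous formula on each closed box $(\tau_{j-1},\tau_j)\in[\lambda-1,\lambda]\times[\rho,\rho+1]$, and these formulas agree where the boxes meet. So $U_{ij}$ is continuous.

*(M2).* Let $y_j$ be the integer nearest to $\tau_j$, with ties rounded down, and take $b_j=g(y_j)$. If $\alpha=0$, both items have left endpoint $\lambda\ge y_{j-1}$. If $\alpha>0$, then $\lambda-\tau_{j-1}>1/2$, so $y_{j-1}=\lambda-1$, and again both left endpoints are at least $y_{j-1}$. Symmetrically, both right endpoints are at most $y_j$.

*(M3).* Write $q^i_j=g_{k_j}$, and let $j\ge1$ be the smallest index with $\tau_j\ge k_j$. It exists because $\tau_n=M=k_n$. Then $\tau_{j-1}\le k_{j-1}$, so $\lambda\le k_{j-1}$ and $\rho\ge k_j$. Both items of $\mathcal M_j(\tau)$ therefore contain $[q^i_{j-1},q^i_j]$.

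Lemma 4 gives a point $\tau$ and an envy-free and proportional allocation with pieces $I_1,\dots,I_n$. The pieces are nonempty, so $y_0<\dots<y_n$. The left endpoint of $I_j$ lies between $y_{j-1}$ and $\lambda\le y_{j-1}+1$. Its right endpoint lies between $\rho\ge y_j-1$ and $y_j$. One of these two endpoints is an integer, and we use it as the anchor. Then $I_j$ is obtained by trimming one of the four permitted choices of $P_j$.

Finally, $I_j$ contains $\langle\lceil\tau_{j-1}\rceil,\lfloor\tau_j\rfloor\rangle$ for every $j$. The residue is therefore covered by the intervals $\langle\lfloor\tau_j\rfloor,\lceil\tau_j\rceil\rangle$ for $1\le j\le n-1$. Each of these is a cell or is empty. ∎

*Proof of Theorem 5.* Take the frame and the vector $t^*$ from Lemma 5. By Theorem 2, some assignment makes CORE return a vector $t\le t^*$ that this assignment supports. The resulting allocation is envy-free and proportional. Its residue is contained in that of $t^*$, so it is worth at most $(n-1)/(nK)\le\varepsilon$ to every agent. Hence some trial passes the test.

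By Lemma 1, the number of queries for arbitrary agents is at most
$$n\Big(n^2K+4^n\,(n^2K)^{n-1}\cdot n!\cdot n(n-1)^2\Big)=n^{O(n)}\varepsilon^{-(n-1)}.\qquad∎$$

## References

[1] S. Alaei, K. Jain, and A. Malekian. Competitive equilibria in two-sided matching markets with general utility functions. *Operations Research* 64(3), 2016.

[2] A. Alkan, G. Demange, and D. Gale. Fair allocation of indivisible goods and criteria of justice. *Econometrica* 59(4), 1991.

[3] G. Amanatidis, G. Christodoulou, J. Fearnley, E. Markakis, C.-A. Psomas, and E. Vakaliou. An improved envy-free cake cutting protocol for four agents. *SAGT*, 2018.

[4] H. Aziz. A deterministic polynomial-query protocol for envy-free cake cutting. arXiv:2611.30002, 2026.

[5] H. Aziz and S. Mackenzie. A discrete and bounded envy-free cake cutting protocol for four agents. *STOC*, 2016.

[6] H. Aziz and S. Mackenzie. A discrete and bounded envy-free cake cutting protocol for any number of agents. *FOCS*, 2016. Full version: arXiv:1604.03655.

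[7] V. Bilò, I. Caragiannis, M. Flammini, A. Igarashi, G. Monaco, D. Peters, C. Vinci, and W. S. Zwicker. Almost envy-free allocations with connected bundles. *Games and Economic Behavior* 131, 2022.

[8] S. J. Brams and A. D. Taylor. An envy-free cake division protocol. *American Mathematical Monthly* 102(1), 1995.

[9] S. Brânzei and N. Nisan. The query complexity of cake cutting. *NeurIPS*, 2022.

[10] G. Demange and D. Gale. The strategy structure of two-sided matching markets. *Econometrica* 53(4), 1985.

[11] A. Filos-Ratsikas, A. Hollender, M. Latifian, and G. Tyrovolas. Envy-free cake-cutting for five agents. arXiv:2611.33149, 2026.

[12] D. Gale. Equilibrium in a discrete exchange economy with money. *International Journal of Game Theory* 13(1), 1984.

[13] A. Hollender and A. Rubinstein. Envy-free cake-cutting for four agents. *FOCS*, 2023.

[14] A. Igarashi. How to cut a discrete cake fairly. *AAAI*, 2023.

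[15] S. Mackenzie and M. Suzuki. Exact envy-free cake cutting with polynomial expected queries. arXiv:2610.28535, 2026.

[16] S. Mackenzie and M. Suzuki. Nearly settling the complexity of connected ε-envy-free cake cutting. arXiv:2611.20890, 2026.

[17] A. D. Procaccia. Thou shalt covet thy neighbor's cake. *IJCAI*, 2009.

[18] A. Psomas. Cutting a cake for human consumption: An elementary $n$-agent cake cutting protocol. arXiv:2610.30370, 2026.

[19] J. Robertson and W. Webb. *Cake-Cutting Algorithms: Be Fair If You Can*. A K Peters, 1998.

[20] E. Segal-Halevi, A. Hassidim, and Y. Aumann. Waste makes haste: Bounded time algorithms for envy-free cake cutting with free disposal. *ACM Transactions on Algorithms* 13(1), 2016. arXiv:1511.02599.

[21] E. Segal-Halevi, S. Nitzan, A. Hassidim, and Y. Aumann. Envy-free division of land. *Mathematics of Operations Research* 45(3), 2020.

[22] W. Stromquist. How to cut a cake fairly. *American Mathematical Monthly* 87(8), 1980.

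[23] W. Stromquist. Envy-free cake divisions cannot be found by finite protocols. *Electronic Journal of Combinatorics* 15, R11, 2008.

[24] F. E. Su. Rental harmony: Sperner's lemma in fair division. *American Mathematical Monthly* 106(10), 1999.

[25] Q. Ye and Y. Bai. Cutting down the tower: Single-exponential envy-free cake cutting. arXiv:2609.05191, 2026.
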